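\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\newcommand{\co}{\mathcal{O}}
\newcommand{\cA}{\tilde{\mathcal{A}}}
\newcommand{\cAa}{\tilde{\mathcal{A}}^{ani}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
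\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\kc}{\mathfrak{c}}
\newcommand{\kD}{\mathfrak{D}}
\newcommand{\kh}{\mathfrak{h}}
\newcommand{\ks}{\mathfrak{s}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\kz}{\mathfrak{z}}
\newcommand{\ab}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bo}{\mathbf{O}}
\newcommand{\so}{\mathbf{SO}}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}

\title{A short proof of geometric stabilization for the Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\noindent\textbf{Abstract:}
We give a new proof of Bouthier's geometric stabilization theorem for the Hitchin--Frenkel--Ng\^o fibration, and of the accompanying fundamental lemma for the spherical Hecke algebra. Neither Ng\^o's support theorem nor the fundamental lemma for Lie algebras is used. A first order deformation argument on the projective line reduces the problem to groups of semisimple rank one and to elements with regular reduction. Verdier duality disposes of the latter.
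\bigskip

\noindent\textbf{R\'esum\'e:}
Nous donnons une nouvelle preuve du th\'eor\`eme de stabilisation g\'eom\'etrique de Bouthier et du lemme fondamental qui l'accompagne, sans utiliser ni le th\'eor\`eme du support de Ng\^o ni le cas des alg\`ebres de Lie. Un calcul infinit\'esimal sur la droite projective nous ram\`ene au rang un et aux \'el\'ements de r\'eduction r\'eguli\`ere, que l'on traite par dualit\'e.

\section*{Introduction}

\subsection{The Hitchin--Frenkel--Ng\^o fibration}
Let $k$ be a finite field of characteristic $p$, and $X$ a smooth projective geometrically connected curve of genus $g_X$ over $k$. Let $G$ be a split connected reductive group with Borel pair $(B,T)$ and Weyl group $W$. \emph{Throughout, $G_{der}$ is simply connected and $p\nmid |W|$.} We identify $\overline{\mathbb Q}_\ell$ with $\CC$.

Fix a divisor $\la=\sum\la_x[x]$ whose coefficients are dominant coweights, and let $V_x$ be the representation of $\hat G$ of highest weight $\la_x$. Frenkel and Ng\^o \cite{FN} consider the $G$-bundles on $X$ equipped with a rational automorphism whose poles are bounded by $\la$. The characteristic polynomial defines a fibration $f:\cM_G\to\cAa$. Here the tilde means that the eigenvalues have been ordered at a point $\infty$, and we keep only the anisotropic locus. The $V_x$ give a Satake complex $\cS_G$ on $\cM_G$. The coroot lattice acts on the fibres of $f$, so each $\kappa\in\hat T$ cuts out a part $(f_*\cS_G)_\kappa$. For $\kappa=1$ it is called the stable part. Precise definitions are in Section \ref{global}.

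Let $H$ be the split group dual to the neutral component of the centralizer $\hat G_\kappa$. It has its own fibration $f^H$, whose base maps to that of $G$ by a morphism $\nu$, and a complex $\cS_H$ attached to the restrictions $V_x|_{\hat H}$. As in \cite{B}, the endoscopy is \emph{split} if $H$ is the only endoscopic group over $X_{\bar k}$ attached to $\kappa$, that is, if every homomorphism $\pi_1(X_{\bar k})\to\pi_0(\hat G_\kappa)$ is trivial. This always holds for $X=\PP^1$.

\subsection{Earlier strategies}
Ng\^o \cite{N} proved geometric stabilization for Lie algebras by using the action of a Picard stack to find the supports of the direct image. Bouthier \cite{B} transposes this method to groups. He needs the regular centralizer of the Vinberg monoid, the dimension of affine Springer fibres, the codimension of the $\delta$-strata, an equivariant substitute for a resolution of singularities, an auxiliary fibration for $H$, and a singular version of Ng\^o's support theorem. Wang's book \cite{W} carries out a program of the same kind for all unramified groups, with $p$ larger than twice the Coxeter number.

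The fundamental lemma for the Hecke algebra can also be reached through characteristic zero. One starts from the Lie algebra case (\cite{N}, or \cite{GWZ} by $p$-adic integration), applies Waldspurger's reductions \cite{Wa1,Wa2} and the trace formula argument of Hales \cite{Ha}, and returns to characteristic $p$ by the work of Bartling and Ito \cite{BI}. This route and Wang's cover non-split groups, which we do not consider.

\subsection{The main theorem}
Part (2) below is \cite[Thm.~0.1]{B}, where $\cS_H$ is written $S_{\eta^*\la,H}$.

\begin{thm}\label{main}
Assume that the endoscopy is split.
\begin{enumerate}
\item The complexes $(f_*\cS_G)_\kappa$ and $\nu_*(f^H_*\cS_H)_{st}$ have the same Frobenius traces on all of $\cAa$.
\item There is an open set $\cA^\natural\subset\cAa$, which contains the open set $\cA^{ani,\flat}$ of \cite{B} and equals $\cAa$ if $g_X\le1$, above which $\cS_G$ is the intersection complex $IC_\la$ and $\cS_H$ is pure and perverse. On $\cA^\natural_{\bar k}$ there is an isomorphism of pure semisimple complexes
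\[(f_*IC_\la)_\kappa\simeq\nu_*(f^H_*\cS_H)_{st}.\]
\end{enumerate}
\end{thm}

The larger open set is useful, since according to \cite[\S1.2]{W} Bouthier's open set rarely meets the endoscopic strata.

\subsection{An identity between orbital integrals}
Let $F=k((t))$. For a representation $V$ of $\hat G$, let $f_V$ and $f_V^H$ be the spherical functions on $G(F)$ and $H(F)$ whose Satake transform is the character of $V$. Write $\kD_G=\prod_\alpha(1-e^\alpha)$ and $\kD_H$ for the discriminants.

\begin{thm}\label{FL}
Let $a_H\in(T/W_H)(F)$ have regular semisimple image $a\in(T/W)(F)$. Then
\begin{equation}\label{fl}
|\kD_G(a)|^{1/2}\,\bo^\kappa_a(f_V)=|\kD_H(a_H)|^{1/2}\,\so_{a_H}(f^H_V),
\end{equation}
where the $\kappa$-orbital integral is based at the Steinberg section.
\end{thm}

This is \cite[Thm.~0.2]{B}. The signs that appear there come from the normalization of the Satake basis, as we check in \S\ref{conv}.

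\subsection{What differs from the earlier proofs}
None of the six ingredients of \cite{B} listed above is needed, and we use no result of \cite{B}, \cite{N} or \cite{W}. The idea is the following. Let $\tau$ be the eigenvalue of a point $a$ of the base, a multivalued rational map $X\to T$. Every first order variation of $\log\tau$ that has valuation $>-1$ everywhere lifts to \emph{every} point of the fibre of $a$. By the exactness of vanishing cycles, these variations are tangent to any support whose generic point is $a$. On $\PP^1$ there are always enough of them to move $\tau$ in all directions at a given point. A moving point of the curve absorbs only one direction, so two independent roots never take the value $1$ at the same point. Away from $\supp(\la)$ this leaves only the computation for $SL_2$.

At $\supp(\la)$ we are left with elliptic elements of regular reduction. For these the difference of the two sides of \eqref{fl} is a polynomial in $q^{-1/2}$ without constant term. Verdier duality exchanges $q$ and $q^{-1}$, and so forces it to vanish.

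Several ideas are borrowed. The passage between local and global statements, and the form of the point count, are Ng\^o's \cite[\S8]{N}. Locating supports by a tangent space calculation, so as to reduce to nodal curves, is the method of Migliorini and Shende \cite{MS}; see also \cite{MSV,dCHM}. Our bundle $\cL_a$ plays the role of the conductor ideal in \cite{DH}. In characteristic $p$, the results of \cite{MS} need a codimension hypothesis, which Lemma \ref{derivation} allows us to avoid. Transversality theorems like Corollary \ref{transv} are due to Bouthier \cite{B2} and Wang \cite{W}. The limit in Proposition \ref{regular} is a case of Wang's asymptotic fundamental lemma, obtained here by a Lang--Weil argument in the spirit of \cite{ZZ}. Playing duality against a degree bound goes back to Kazhdan--Lusztig and Goresky--MacPherson (see \cite[\S7.3]{N}).
\medskip

Section \ref{local} contains the local computations. Section \ref{global} defines the fibrations and proves that they are proper. Section \ref{ic} gives the deformation argument and identifies the intersection complex. Section \ref{supports} describes the generic points of the supports. Section \ref{count} counts points and proves both theorems.

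\section{Orbital integrals}\label{local}

\subsection{The adjoint quotient}\label{adjoint}
Let $R$ be the set of roots and $r$ the semisimple rank. Let $\La=X_*(T)$, let $\La_0\subset\La$ be the coroot lattice and $\La_{ad}=X_*(T_{ad})\supset\La_0$. Let $\det:G\to G^{ab}=G/G_{der}$ be the projection. We view $\kappa$ as a character of $\La$, with stabilizer $W_\kappa\subset W$. The group $H$ has maximal torus $T$ and roots $R_H=\{\alpha\mid\kappa(\check\alpha)=1\}$, and it also maps to $G^{ab}$. We have $W_\kappa/W_H=\pi_0(\hat G_\kappa)$.

Semisimple elements have connected centralizers when the derived group is simply connected. So $W$ acts freely on the set $T^\circ$ of regular elements of $T$. The same theorem, applied to an extension of $\kappa|_{\La_0}$ to $\La_{ad}$, shows that for $w\in W$,
\begin{equation}\label{WH}
w\in W_H\iff\kappa\big((1-w)\La_{ad}\big)=1.
\end{equation}

Put $\kc=T/W$ and $\kc_H=T/W_H$, with the usual maps $\chi:G\to\kc$ and $\chi_H:H\to\kc_H$. We have $\kc=G^{ab}\times\ab^r$, the coordinates being $\det$ and the characters $\chi_i$ attached to lifts $\omega_i$ of the fundamental weights. Steinberg's section $\epsilon:\kc\to G$ takes its values among the regular elements of $BcB$, where $c$ is a \emph{Coxeter element}, that is, a product of all the simple reflections in some order \cite{St}. We let $\cB\subset\kc$ be the image of the closed set of elements of $T$ killed by two non-proportional roots.

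Fix a central extension $H'\to H$ by a split torus, with $H'_{der}$ simply connected. Suppose that the stabilizer of $\tau\in T$ in $W_H$ is generated by reflections $s_\alpha$ with $\alpha(\tau)=1$. Then it fixes every lift of $\tau$, so $\kc_{H'}\to\kc_H$ is a torsor under the kernel near $\chi_H(\tau)$. Hence a point of $\kc_H$ with values in a local ring, whose closed point is of this kind, lifts to $\kc_{H'}$. By the Steinberg section of $H'$ it then lifts to $H$.

\subsection{Definitions}
In this section $F=k((t))$, $\co=k[[t]]$, $q=|k|$ and $K=G(\co)$. A breve denotes the same objects over $\bar k$, $\sigma$ is the Frobenius, $v$ is the valuation, and $\Gr=G(\breve F)/\breve K$. By the Lusztig--Kato formula \cite{Gr}, if $V$ is irreducible of highest weight $\la$, then
\begin{equation}\label{kato}
f_V=\sum_{\mu\le\la}q^{-\langle\rho,\mu\rangle}m_{\la\mu}(q^{-1})\,1_{Kt^\mu K},\qquad m_{\la\la}=1,\quad m_{\la\mu}(z)\in z\mathbb N[z]\ \text{ for }\mu<\la.
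\end{equation}
We extend $f_V$ to $G(\breve F)$ by the same formula.

Let $a\in\kc(F)$ be regular semisimple, and choose $\tau\in T^\circ(F^{sep})$ above it. We get a homomorphism from $\Gamma=\Gal(F^{sep}/F)$ to $W$, hence a tame twist $S$ of $T$. It is canonically the centralizer of any $\g\in G(F)$ above $a$. If $a$ comes from $a_H$, we take $\tau$ above $a_H$, so that $\Gamma$ maps to $W_H$. Kottwitz's homomorphism $S(\breve F)\to\La_\Gamma$ identifies $\La_\Gamma$ with the $\sigma$-coinvariants of $S(\breve F)$ \cite[\S7]{K2}. It sends the norm of $\mu(t^{1/e})$ to $\mu$, whenever $\breve F(t^{1/e})$ is a tame splitting field. So if $\Gamma$ maps to $W_\kappa$, then $\kappa$ is a character of $S(\breve F)$. Given a Haar measure on $S(F)$, put
\begin{equation}\label{orb}
\bo^\kappa_\g(f_V)=\sum_{(b,g)}\frac{\kappa(b)\,f_V(g^{-1}\g g)}{\vol\big(S(F)\cap g\breve Kg^{-1}\big)}.
\end{equation}
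The sum is over the pairs $(b,g)\in S(\breve F)\times\Gr$ with $b\sigma(g)=g$, modulo the action $y(b,g)=(yb\sigma(y)^{-1},yg)$ of $S(\breve F)$. This is the usual $\kappa$-orbital integral for $\vol(K)=1$. Indeed, by Lang's theorem $g$ has a representative with $b\sigma(g)=g$ in $G(\breve F)$, and $g^{-1}\g g$ is then a stable conjugate of $\g$ with invariant $b$. The opposite convention for invariants replaces $\kappa$ by $\kappa^{-1}$, which does not change $H$. If $S$ is unramified and $\vol S(\co)=1$, then \eqref{orb} becomes
\begin{equation}\label{orbnr}
\bo^\kappa_\g(f_V)=\sum_{g\in(\La\backslash\Gr)^\sigma}\kappa(\mu_g)f_V(g^{-1}\g g),\qquad\text{where }t^{\mu_g}\sigma(g)=g.
\end{equation}

We put $\bo^\kappa_a=\bo^\kappa_{\epsilon(a)}$. The stable integral $\so_{a_H}$ is given by \eqref{orb} for $H$, the trivial character, the same measure on $S(F)$, and any $\g_H\in H(F)$ above $a_H$. We call the two sides of \eqref{fl} $J^G$ and $J^H$. Like all regular semisimple orbital integrals, they are locally constant in $a_H$.

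\begin{lem}\label{base}
If $\Gamma$ maps to $W_H$, then $\bo^\kappa_a=\bo^\kappa_\g$ for every $\g\in G(F)$ above $a$ that lies in $Bc'B$ for some Coxeter element $c'$.
\end{lem}

\begin{proof}
Conjugating $\g$ by $G_{ad}(F)$ multiplies the integral by the value of $\kappa$ on an element of the kernel of $(\La_0)_\Gamma\to(\La_{ad})_\Gamma$. This value is $1$ by \eqref{WH}. So it suffices to show that $\g$ and $\epsilon(a)$ are conjugate under $G_{ad}(F)$.

Write $\g$ as a product of rational elements of the cells $Bs_iB$. Conjugation by the first factor permutes the factors cyclically. Cyclic permutations and exchanges of commuting neighbours connect all orderings of the $s_i$ \cite[V.6.1]{Bki}, so we may assume $c'=c$. Let $U$ be the unipotent radical of $B$. The two elements lie in $U\dot cU$ and $Uy\dot cU$, with $y\in(T\cap G_{der})(F)$. If $c=s_1\cdots s_r$, the vectors $(1-c)\check\omega_i=s_1\cdots s_{i-1}\check\alpha_i$ form a basis of $\La_0$. So $1-c:T_{ad}\to T\cap G_{der}$ is an isomorphism, and we may assume $y=1$. Finally, conjugation gives an isomorphism $U\times(U\dot c\cap\dot cU^-)\to U\dot cU$ (\cite[8.9]{St}, \cite[3.6]{HL}), and $\chi$ is injective on $U\dot c\cap\dot cU^-$ \cite[7.9]{St}.
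\end{proof}

The next lemma is a variant of \cite[7.5]{K1}.

\begin{lem}\label{ramified}
If $\Gamma$ maps to $W_\kappa$ and the inertia group does not map to $W_H$, then $\bo^\kappa_a(f_V)=0$.
\end{lem}

\begin{proof}
Let $e=|W|$. A generator of tame inertia acts by some $w\notin W_H$ and multiplies $t^{1/e}$ by a root of unity $\zeta$. By \eqref{WH} there is $\xi\in\La_{ad}$ such that $\mu=(1-w)\xi$ has $\kappa(\mu)\ne1$. The norm of $\mu(t^{1/e})$ is the value at $\zeta$ of the cocharacter
\[\sum_{i=0}^{e-1}iw^i\mu=\Big(\sum_{i=0}^{e-1}w^i\xi\Big)-e\xi.\]
The first term on the right gives a unit of a split subtorus of $S_{\breve F}$, on which $\kappa$ is trivial. So the central element $z=(e\xi)(\zeta)$ has $\kappa(z)\neq1$. The substitution $b\mapsto zb$ shows that \eqref{orb} equals $\kappa(z)$ times itself.
\end{proof}

\subsection{Descent and rank one}
We call $a$ \emph{elliptic} if $\La_0^\Gamma=0$. We call it \emph{unbounded} if its image in $(T_{ad}/W)(F)$ is not integral. An unbounded class is not elliptic, because $v(\tau)\in\La\otimes\mathbb Q$ is then invariant and not central.

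\begin{lem}\label{levi}
If $a$ is not elliptic, \eqref{fl} follows from Theorem \ref{FL} for a proper Levi subgroup of $G$.
\end{lem}

\begin{proof}
Let $M$ and $M_H$ be the centralizers in $G$ and $H$ of a nonzero element of $\La_0^\Gamma$. After conjugating $(\tau,\kappa)$ by $W$, we may assume that $M$ is standard. The group $M_H$ is attached to $(M,\kappa)$, and $\Gamma$ maps to its Weyl group. Let $\g\in M(F)$ be the Steinberg representative of $\tau$ for $M$. As $\g$ is regular in $G$, it is conjugate to $\g n$ for every rational $n$ in the unipotent radical of the opposite parabolic subgroup. Take $n=\prod x_{-\alpha}(1)$, the product over the simple roots outside $M$. Then $\g n$ lies in a Coxeter cell, so $\bo^\kappa_a=\bo^\kappa_\g$ by Lemma \ref{base}.

The conjugacy classes in the stable class of $\g$ are the same for $M$ and for $G$, because $H^1(F,M)\to H^1(F,G)$ is injective. For each of them, the Iwasawa decomposition turns the normalized orbital integral of $f_V$ into that of its constant term, which is $f_{V|\hat M}$. The same holds for $M_H\subset H$.
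\end{proof}

\begin{lem}\label{rankone}
Identity \eqref{fl} holds if $V$ is trivial, $a\in\kc(\co)$, and the reduction of $a$ is not in $\cB$.
\end{lem}

\begin{proof}
At most one pair of roots $\pm\alpha$ kills the reduction $\bar\tau$, and the stabilizer of $\bar\tau$ in $W$ is trivial or $\{1,s_\alpha\}$ accordingly. Since $s_\alpha\in W_H$ only if $\alpha\in R_H$, we can take $\g_H\in H(\co)$ by \S\ref{adjoint}. Let $\g=\epsilon(a)\in K$.

Let $s$ be the part of order prime to $p$ in the topological Jordan decomposition of $\g$. A point of $\Gr$ fixed by $\g$ is fixed by $s$. Since $s$ is $\breve K$-conjugate to $\bar\tau\in T(\bar k)$, the Iwasawa decomposition shows that its fixed points form the affine Grassmannian of its connected centralizer $G_s$, a reductive group over $\co$. So \eqref{orb} can be computed in $G_s$. Likewise the stable integral can be computed in a group $H_s$.

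If there is no root $\alpha$, or if $\alpha\in R_H$, then $G_s$ and $H_s$ are unramified groups with the same root datum and Galois action. An isomorphism between them over $\co$ matches the stable classes of $\g$ and $\g_H$. All the $\kappa(b)$ equal $1$, because $\kappa$ kills the coroots of $G_s$. Also $|\kD_G|=|\kD_H|$, so \eqref{fl} holds.

If $\alpha\notin R_H$, then $H_s=S$ is unramified and $J^H=1$ for $\vol S(\co)=1$. Put $m=v(\alpha(\tau)-1)$. We must show that \eqref{orbnr} equals $q^m$, which is the computation of \cite{LL}. In the tree of $G_s$ over $\breve F$, the element $\g$ fixes the vertices at distance at most $m$ from the apartment of $S$. The base vertex $o$ is at distance exactly $m$, since the reduction of $\g$ is a regular element of $G$ and so is not central in $G_s$. The set $\La\backslash\Gr_{G_s}$ consists of the vertices at even distance from $o$, modulo $t^{\ZZ\check\alpha}$.

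If $\sigma\alpha=\alpha$, the sum is $1+\sum_{j=1}^m(q-1)q^{j-1}=q^m$. If $\sigma\alpha=-\alpha$, then $\kappa(\check\alpha)=-1$, and $\sigma$ and $t^{\check\alpha}\sigma$ reflect the apartment in two adjacent vertices. The first contributes the distances $j\equiv m \pmod 2$ and the second contributes the others. The sum is $(-1)^m+\sum_{j=1}^m(-1)^{m-j}(q+1)q^{j-1}=q^m$.
\end{proof}

\subsection{Elements with regular reduction}
We say that $a_H$ has \emph{regular reduction of type} $w\in W_H$ if $\tau\in T^\circ(\breve\co)$ and $w\sigma(\tau)=\tau$. We then take $\vol S(\co)=1$. The element $w$ is \emph{elliptic} if $\La_0^w=0$.

\begin{prop}\label{regular}
Fix $V$ and an elliptic $w\in W_H$. There is a polynomial $P_\kappa(w,z)\in z^{-1}\CC[z^{-1}]$ such that, for every finite extension $\mathbb F_q$ of $k$ and every class over $\mathbb F_q((t))$ with regular reduction of type $w$,
\[J^G-J^H=P_\kappa(w,q^{1/2}).\]
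\end{prop}

\begin{proof}
The discriminants are units, and the elements $\g\in K$ above $a$ are all $K$-conjugate. We show that $\bo^\kappa_\g(f_V)$ is a Laurent polynomial in $q^{1/2}$, independent of $\tau$, which tends to the dimension of the zero weight space $V[0]$ as $q\to\infty$. The argument does not use simple connectedness, so it also applies to $H$ and the trivial character. This will prove the proposition.
\smallskip

\emph{Polynomiality.} The stable conjugates $\g_\mu$ of $\g$ are indexed by $\mu\in\La_0/(1-w)\La$. The element $t^\mu w$ of the affine Weyl group has a single fixed point, which is a vertex $x$. By Lang's theorem we can take $\g_\mu$ in the parahoric subgroup of $x$, with regular semisimple image $\bar\g_\mu$ of type $t^\mu w$ in the reductive quotient $G_x$. It fixes no other point of the reduced building of $G(F)$ \cite[3.6.1]{Ti}.

The orbital integral at $\g_\mu$ is a trace on the Hecke algebra of an Iwahori subgroup $I$. By He and Nie \cite[\S2]{HN}, conjugations by simple reflections that never increase the length bring any element of the affine Weyl group to the form $uy$ with the following properties: $u$ lies in a finite standard parabolic subgroup $W_J$; $y$ normalizes $J$ and is minimal in $W_Jy$; and $\ell(y^n)=n\ell(y)$ for all $n\ge1$. By the quadratic relation and induction on the length, every standard basis element is therefore congruent, modulo commutators, to a combination of such $T_{uy}$ with coefficients in $\ZZ[q]$.

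If $y\ne1$, the $n$-th power of an element of $IuyI$ lies in $IW_Jy^nI$. So $IuyI$ contains no conjugate of $\g_\mu$. If $y=1$, a chamber in relative position $u$ with its image by $\g_\mu$ has a facet fixed by $\g_\mu$, so it contains $x$. The integral of $T_u$ is thus $\vol(I)$ times a finite sum, indexed independently of $q$, of numbers
\[\Tr\big(\bar\g_\mu T_{u'},\CC[(G_x/B_x)(\mathbb F_q)]\big)=\sum_E\Tr(T_{u'},E)\,\rho_E(\bar\g_\mu).\]
Here $E$ runs over the simple modules of the finite Hecke algebra, whose characters have values in $\ZZ[q^{1/2}]$, and $\rho_E$ is the corresponding unipotent character. The integer $\rho_E(\bar\g_\mu)$ is the multiplicity of $\rho_E$ in the Deligne--Lusztig character $R_{t^\mu w}(1)$ \cite[7.9]{DL}, which does not depend on $q$ \cite[4.23]{Lu}. So the orbital integral of $1_{Kt^\la K}$ at $\g_\mu$ is given by an element of $\mathbb Q(q^{1/2})$. It is an integer for every $q$, hence a polynomial. We conclude by \eqref{kato}.
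\smallskip

\emph{The limit.} We may assume that $V$ is irreducible of highest weight $\la\in\La_0$, since otherwise both the integral and $V[0]$ vanish. Let $n=\dim T$. For \emph{any} $w\in W_H$, there are asymptotically $q^n$ constant elements $\tau\in T^\circ(\bar k)$ of type $w$. Let $I_w(q)$ be the mean of the corresponding integrals. It suffices to show that $I_w(q)\to\dim V[0]$.

Let $\cX_\la$ be the set of $(\tau,g)\in T^\circ\times\Gr$ with $g^{-1}\tau g\in\breve Kt^\la\breve K$. It is the disjoint union of the $\La$-translates of the part $\cX^0_\la$ where $g\in U(\breve F)\breve K/\breve K$. The map $u\mapsto u^{-1}\tau u\tau^{-1}$ is an automorphism of $U\times T^\circ$ over $T^\circ$. So $\cX^0_\la$ is of finite type, and $I_1(q)=\dim V[0]$ by the definition of the Satake transform. By the positivity in \eqref{kato} and the Lang--Weil estimate, $\dim\cX^0_\la\le n+\langle\rho,\la\rangle$ for every $\la$. The terms $\mu<\la$ of \eqref{kato} are therefore negligible. It follows that $\cX^0_\la$ has exactly $\dim V[0]$ geometric components of dimension $n+\langle\rho,\la\rangle$, each defined over $k$.

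Let $\mathcal C$ be the set of irreducible closed subvarieties of $\cX_\la$ of this dimension. Since $T$ is connected, $\La\rtimes W$ acts on $\mathcal C$. The action of $\La$ is free, with $\dim V[0]$ orbits. So $\mathcal E=\CC[\mathcal C]\otimes_\La\kappa^{-1}$ is a representation of $W_H$ of dimension $\dim V[0]$. By \eqref{orbnr}, $I_w(q)$ is a weighted count of the points of the $\cX^0_\mu$ fixed by the maps $t^\xi\dot w\sigma$, with a factor $\kappa(\xi)$. Only finitely many $\xi$ occur, and for these $t^\xi\dot w$ has finite order. The Lang--Weil estimate for these twisted Frobenius maps gives
\[\lim I_w(q)=\Tr(w,\mathcal E).\]

Take $w=s_\alpha$ with $\alpha\in R_H$. By descent, $I_w(q)$ is the analogous mean of \emph{stable} integrals on the Levi subgroup $M$ with roots $\pm\alpha$. For the trivial character and an irreducible constituent $V'$ of $V|_{\hat M}$, the analogue of $\mathcal E$ is a permutation representation of dimension $\dim V'[0]\le1$, so it is trivial. Hence $\Tr(s_\alpha,\mathcal E)=\dim V[0]=\dim\mathcal E$. Every reflection of $W_H$ thus acts trivially on $\mathcal E$, and so does $W_H$.
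\end{proof}

\section{Global constructions}\label{global}

Sections \ref{global} to \ref{supports} are written for $H$. They apply to $G$, which is the case $\kappa=1$. The letter $\Omega$ denotes an algebraically closed field containing $k$.

\subsection{The fibration}\label{fibration}
For $\omega\in X^*(T)$ put $D_\omega=\sum_x\max_{w\in W}\langle-\omega,w\la_x\rangle[x]$, and let
\[\cT=\Spec_X\bigoplus_\omega\co_X(-D_\omega)\,e^\omega.\]
This $X$-scheme is $T$ away from $\supp(\la)$, and it carries an action of $W$. The quotient $\cT/W$ is the product of a $G^{ab}$-torsor and the vector bundle $\bigoplus_i\co_X(D_{\omega_i})$, where $D_{\omega_i}=\langle\omega_i,-w_0\la\rangle$. Its sections form the Hitchin base of \cite{B}. Let $\cT^\circ$ be the open set where $W$ acts freely.

Enlarging $k$ if necessary, fix $\infty\in X(k)$. Let $\cA_H$ be the scheme of pairs $(a_H,\tilde\infty)$, where $a_H$ is a section of $\cT/W_H$ and $\tilde\infty\in\cT^\circ$ lies above $a_H(\infty)$. We write $\cA$, or $\cA_\la$, for $\cA_G$. Let $\nu:\cA_H\to\cA$ be the natural map.

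For $a\in\cA(\Omega)$, the point $\tilde\infty$ determines a lift $\tau$ of $a$ to $\cT^\circ$ on the formal disc at $\infty$. It defines a homomorphism from the Galois group of $\Omega(X)$ to $W$, with image $W_a$, and a twist $S$ of $T$. The fibre $\nu^{-1}(a)$ has one point if $W_a\subset W_H$, and is empty otherwise. If $a$ is defined over $k$, so is $S$. The arithmetic Galois group then also has image $W_a$, because the splitting field has a rational place above $\infty$.

The \emph{anisotropic locus} $\cAa$ is defined by $\La_0^{W_a}=0$. It is open. Indeed, $w\in W_a$ means that $\tilde\infty$ and $w\tilde\infty$ are on the same connected component of $a^*\cT^\circ$, and this is an open condition in a smooth family (EGA IV, 15.6.5). From now on we work above $\cAa$. We may assume that $H$ has semisimple rank $r$, since otherwise nothing in $\cA_H$ lies above $\cAa$.

Let $\cM_H$ be the stack that classifies the following data:
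\begin{itemize}
\item an $H$-bundle $E$ on $X$ such that $\det E$ has degree zero, with a trivialization of $\det E$ at $\infty$;
\item an automorphism $\phi$ of $E$ outside $\supp(\la)$, whose relative position at each $x$ lies in the reduced support $\Gr_x$ of the Satake sheaf of $V_x|_{\hat H}$;
\item a point $\tilde\infty$ such that $(\chi_H(\phi),\tilde\infty)\in\nu^{-1}(\cAa)$.
\end{itemize}
The last condition makes sense because $\chi_H(\phi)$ is a section of $\cT/W_H$. As $\Gr_x$ is reduced, this can be checked on geometric points. There it holds because the valuation of the eigenvalue of an element of $H(\co)t^\mu H(\co)$ lies in the convex hull of $W_H\mu$. The trivialization at $\infty$ only serves to remove central automorphisms; see \S\ref{conv}. We obtain $f^H:\cM_H\to\cA_H$, and we put $\pi_H=\nu\circ f^H$.

Restriction to the formal discs gives a map $\ev:\cM_H\to\cH$, where $\cH$ is the quotient of $\prod_{x\in\supp(\la)}\Gr_x$ by a large enough jet group of $H$. Put $l=\dim G^{ab}$ and $e=(g_X+1)l$. We define
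\[\cS_H=\ev^*\Big(\mathop{\boxtimes}_x IC(V_x|_{\hat H})\Big)[e](e/2),\qquad\cK_H=\pi_{H*}\cS_H,\]
where the Satake sheaves are normalized to be perverse and of weight zero on $\prod\Gr_x$.

On the punctured disc at $\infty$, the lift $\tau$ identifies the centralizer of $\phi$ with $T$. For $\mu\in\La_0$ we can thus reglue $(E,\phi)$ along this punctured disc by $t_\infty^\mu$. This is an action of $\La_0$ on $\cM_H$ that preserves $f^H$ and $\ev$. Let ${}^pH^i(\cK_H)_\kappa$ be the generalized eigenspace of $\La_0$ for $\kappa$, and put $\cK_{H,\kappa}=\bigoplus_i{}^pH^i(\cK_H)_\kappa[-i]$. The complexes compared in Theorem \ref{main} are $\cK_{G,\kappa}$ and $\cK_{H,1}$.

\subsection{Properness}
The following argument is classical \cite{Fa,CL}. Since $p\nmid|W|$, we have $\kh=\kz\oplus\kh_{der}$ and $\kt=\kz\oplus\kt_0$, with $\kt_0=\La_0\otimes k=\La_{ad}\otimes k$. Moreover $\kh$ has a nondegenerate invariant bilinear form. We write $\ks=\Lie S=\kz\oplus\ks_0$ accordingly.

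\begin{prop}\label{proper}
The stack $\cM_H$ is Deligne--Mumford, and $\pi_H$ is proper.
\end{prop}

\begin{proof}
An infinitesimal automorphism is an element of $\ks_0$ whose eigenvalues have no pole. It is therefore constant, and lies in $\kt_0^{W_a}=0$.

\emph{Finite type.} By Harder \cite{Hr}, there is a constant $C$ such that every $H$-bundle on $X_\Omega$ has a Borel reduction of degree $\ge-C$ on each simple root. It suffices to bound these degrees from above. For a simple root $\alpha$, choose a representation with a highest weight line whose stabilizer is the maximal parabolic subgroup $P_\alpha$. In the associated bundle, the degree of this line exceeds the degrees of the other weights by at least $\deg\alpha-C'$, for a constant $C'$. The poles of $\phi$ are bounded, so $\phi$ preserves the line if $\deg\alpha$ is large. Then $S$ lies in a proper parabolic subgroup over $\Omega(X)$, which contradicts anisotropy.

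\emph{Existence of limits.} Let $A$ be a discrete valuation ring with fraction field $L$. Let $a\in\cAa(A)$, and let $(E,\phi)$ be an $L$-point above $a$. Let $A'$ be the local ring of $X_A$ at the generic point of the special fibre. Then $a$ is regular semisimple over $A'$, and $\chi_H(\phi)\in\kc_H(A')$ because $\kc_H\to\kc$ is finite. Lift this point to $\g\in H(A')$ as in \S\ref{adjoint}. Torsors under $H$ and under tori are trivial over $\bar L(X)$. So, after a finite extension of $L$, the pair $(E,\phi)$ is generically isomorphic to the trivial bundle with $\g$. Gluing extends it to the complement of finitely many closed points of the regular surface $X_A$. The bundle extends across these points \cite[6.13]{CS}, and then $\phi$ extends outside $\supp(\la)$ by normality. The conditions on the poles and on $\tilde\infty$ are closed. After a further finite extension, a central automorphism makes the trivialization at $\infty$ integral.

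\emph{Separatedness.} Consider an isomorphism over $L$ between two $A$-points above $a$. By normality it suffices to extend it over $A'$. There the isomorphisms form a torsor under the torus $S$, so the obstruction is a valuation in $\La^{W_{\bar a}}$, where $\bar a$ is the special point. The induced isomorphism of $G^{ab}$-bundles extends, because it respects the trivializations at $\infty$. So the valuation lies in $\La_0^{W_{\bar a}}=0$.
\end{proof}

\section{The intersection complex}\label{ic}

\subsection{A vector bundle of variations}
Let $a\in\cAa(\Omega)$ and $F=\Omega(X)$. For $x\in X(\Omega)$, the space $\ks_0(F_x)$ consists of the vectors of $\kt_0\otimes F_x^{sep}$ fixed by inertia. Let $v_x$ denote the least valuation of the coordinates of such a vector. We define a vector bundle $\cL_a$ on $X_\Omega$, with generic fibre $\ks_0$, by the lattices
\[\cL_x=\{Y\in\ks_0(F_x)\mid v_x(Y)>-1\}.\]
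Inertia is tame, so $\kt_0\otimes\Omega$ has a basis of eigenvectors $e_j$, and $\cL_x$ has a basis $t_x^{-r_j}e_j$ with $0\le r_j<1$. The dual lattice is therefore $\{v_x\ge0\}$. A global section of $\cL_a^\vee$ is constant on the splitting cover, so
\begin{equation}\label{positive}
H^0(X_\Omega,\cL_a^\vee)=(\kt_0\otimes\Omega)^{W_a}=0.
\end{equation}
It follows that $H^1(\cL_a)=0$ if $g_X\le1$, and that \emph{$\cL_a$ is generated by its global sections if $X=\PP^1$}.

For $Y\in\ks$, let $\theta(Y)=d\chi(Y\tau)$ be the variation of $a$ obtained when $\log\tau$ varies by $Y$. The map $\theta$ is injective, since $T^\circ\to\kc$ is \'etale. If $Y\in\cL_x$, then $d\chi_i(Y\tau)$ lies in $F_x$ and has a pole of order less than $1+\mathrm{ord}_xD_{\omega_i}$. So $\theta$ maps $\cL_a$ into $\bigoplus_i\co(D_{\omega_i})$, and $H^0(\cL_a)$ into the tangent space $T_a\cA$.

\begin{lem}\label{flat}
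If $a\in\cA^{ani,\flat}$, then $H^1(\cL_a)=0$.
\end{lem}

\begin{proof}
Put $d_x=\langle2\rho,\la_x\rangle+v_x(\kD_G(a))$ and $d_{sing}=\sum_{d_x\ge2}d_x$. All we use from the definition of $\cA^{\flat}$ in \cite[\S3.1]{B} is that $\deg D_{\omega_i}>2g_X-2+3d_{sing}$ for all $i$. (We read the relation $\prec$ of \cite{B} as a strict inequality, as is done in \cite[\S5.6]{B}.)

Put $\rho'=\sum\omega_i$. The Jacobian of the $\chi_i$ along $\kt_0$ is, up to sign, the Weyl denominator \cite[8.2]{St}
\begin{equation}\label{weyl}
\delta=e^{\rho'}\prod_{\alpha>0}(1-e^{-\alpha}),\qquad\delta^2=\pm e^{2\rho'-2\rho}\,\kD_G,
\end{equation}
and $2\rho'-2\rho$ is a character of $G$. So $\theta(\cL_x)$ has colength $d_x/2-\sum r_j$ in $\bigoplus\co(D_{\omega_i})$. This integer is at most $d_x/2$, and it vanishes if $d_x\le1$. Hence $\cL_a$ contains $\bigoplus\co(D_{\omega_i}-N)$ for a divisor $N$ of degree at most $d_{sing}/2$. This subsheaf has full rank and has no $H^1$.
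\end{proof}

\subsection{The lifting theorem}
Let $(E,\phi)$ be a point of $\cM_H$ above $a$. Describe it by $\g\in H(F)$ and $g\in H(\ab)$, where $\ab\supset\OO$ are the ad\`eles and integral ad\`eles of $F$. There is an orthogonal decomposition $\kh_F=\ks\oplus(1-\Ad\g)\kh_F$. Let $\pr$ be the projection to $\ks$.

\begin{lem}\label{proj}
For every $x$, the lattice $\pr(\Ad(g_x)\kh(\co_x))$ contains $\cL_x$.
\end{lem}

\begin{proof}
The lattice $\Ad(g_x)\kh(\co_x)$ is self-dual, so the dual of its projection is its intersection with $\ks(F_x)$. An element of this intersection has integral eigenvalues in a faithful representation, so it satisfies $v_x\ge0$. Its pairing with an element of $\cL_x$ lies in $F_x$ and has valuation $>-1$. The pairing is therefore integral.
\end{proof}

\begin{thm}\label{lift}
Suppose that $H^1(\cL_a)=0$. Then $\ev$ is smooth at every point of $\pi_H^{-1}(a)$. Let $h$ be a function near $a$ such that $dh(\theta(Y_0))\ne0$ for some $Y_0\in H^0(\cL_a)$. Then $(\ev,h\circ\pi_H)$, with target $\cH\times\ab^1$, is also smooth at these points.
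\end{thm}

\begin{proof}
Let $A'\to A$ be a surjection of Artin local $\Omega$-algebras with residue field $\Omega$ and kernel $\Omega\varepsilon$. A deformation of our point over $A$ is given by $\g_A\in H(F\otimes A)$ and $g_A\in H(\ab\otimes A)$; the data at $\infty$ lift without obstruction. A lift to $A'$ of its image in $\cH$ is represented by lifts $y'_x$ of $g_{A,x}^{-1}\g_Ag_{A,x}$ lying above $\Gr_x$, for $x\in\supp(\la)$. Choose integral lifts $y'_x$ at the other places, and lifts $\g'$, $g'$ of $\g_A$, $g_A$. Then
\[\g'=(1+\varepsilon Y)\,g'y'g'^{-1}\qquad\text{with }Y\in\kh(\ab).\]
We need to arrange that $Y=0$. We are free to change $\g'$, to change $g'$, and to multiply $y'$ on the left by $1+\varepsilon\kh(\OO)$, which does not affect the lift in $\cH$. These operations change $Y$ by arbitrary elements of
\[\kh(F),\qquad(1-\Ad\g)\kh(\ab),\qquad\Ad(g)\kh(\OO).\]
The second space is the kernel of $\pr$. By Lemma \ref{proj}, the sum of the last two contains $\kz(\OO)\oplus\prod\cL_x$.

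Since $\Gr_x$ is reduced, $\det\g_A/\det\g$ has no pole and lies in $G^{ab}(A)$. Choose $\g'$ with $\det\g'/\det\g\in G^{ab}(A')$. Then the central component of $Y$ lies in $\kz(\OO)$. The remaining obstruction lies in a quotient of $\ks_0(\ab)/(\ks_0(F)+\prod\cL_x)=H^1(\cL_a)=0$. So $\ev$ is smooth.

Given a solution and $c\in\Omega$, replace $\g'$ by $(1+\varepsilon cY_0)\g'$. Since $Y_0\in\prod\cL_x$, the last two operations restore the equation $Y=0$. The value of $h$ has changed by $\varepsilon c\,dh(\theta(Y_0))$. So any lift of the value of $h$ can be attained.
\end{proof}

Let $\cA^\natural$ be the largest open subset of $\cAa$ above which $\ev$ is smooth and the preimage of each Schubert stratum $(\mu_x)$ has pure dimension $\sum_x\langle2\rho_H,\mu_x\rangle+e$, both for $H$ and for $G$. The sum is over geometric points. Above $\cA^\natural$, the complex $\cS_G$ is $IC_\la$, and $\cS_H$ is a sum of intersection complexes. Both are perverse, pure of weight zero and Verdier self-dual.

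\begin{cor}\label{transv}
The set $\cA^\natural$ contains every point with $H^1(\cL_a)=0$. In particular it contains $\cA^{ani,\flat}$, and it equals $\cAa$ if $g_X\le1$.
\end{cor}

\begin{proof}
By Theorem \ref{lift} and properness, only the dimension remains to be checked. Forget the trivialization at $\infty$, which contributes $l$. The preimage of a stratum is smooth, and its deformations are governed by the complex
\[\ad E\xrightarrow{\,1-\Ad\phi\,}\ad E+\Ad(\phi)\ad E.\]
By Riemann--Roch, its hypercohomology satisfies $h^1-h^0=\sum\langle2\rho_H,\mu_x\rangle+h^2$. By Lemma \ref{proj}, $h^2=h^1(\pr(\ad E))=h^1(\kz\otimes\co_X)=g_Xl$.
\end{proof}

\section{A support theorem on the projective line}\label{supports}

\begin{thm}\label{support}
Let $X=\PP^1$, and let $Z\subset\cAa_{\bar k}$ be the support of a simple subquotient of some ${}^pH^i(\cK_H)$. All $a$ in a dense open subset of $Z$ have the following properties.
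\begin{enumerate}
\item For every $x\notin\supp(\la)$, we have $a(x)\notin\cB$.
\item At the point $0$, either $a$ is unbounded, or $\tau\in t^\mu T^\circ(\breve\co)$ with $\mu\in\La$ central.
\end{enumerate}
\end{thm}

Let $k_Z$ be the function field of $Z$, let $\Omega$ be its algebraic closure, and let $a\in Z(\Omega)$ be the generic point.

\begin{lem}\label{tangent}
The space $\theta(H^0(\cL_a))$ is tangent to $Z$.
\end{lem}

\begin{proof}
Suppose not. Then some function $h$, defined near $a$ and vanishing on $Z$, satisfies the hypothesis of Theorem \ref{lift}. By properness, $(\ev,h\circ\pi_H)$ is smooth above a neighbourhood of $a$, to which we restrict. The projection $\cH\times\ab^1\to\ab^1$ is locally acyclic for any complex pulled back from $\cH$ \cite[2.16]{De}. Local acyclicity is preserved by smooth pullback and by proper direct image. So the vanishing cycles of $\cK_H$ along $h=0$ are zero.

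The vanishing cycle functor, suitably shifted, is exact for the perverse $t$-structure \cite[\S4]{Il}. It therefore kills every subquotient of every ${}^pH^i(\cK_H)$. But it is the identity on perverse sheaves supported in $h^{-1}(0)$. This is a contradiction.
\end{proof}

\begin{lem}\label{derivation}
Let $v$ be a valuation of $\Omega(X)^{sep}$ above $x\in X(\Omega)$. The group
\[\Xi=\{\omega\in\ZZ R\mid v(\omega(\tau)-1)>0\}\]
has rank at most one. It is zero if $x\in X(\bar k)$.
\end{lem}

\begin{proof}
The quotient $\ZZ R/\Xi$ has no $p$-torsion. So $\kt'=\Hom(\Xi,\Omega)$ is a quotient of $\kt_0\otimes\Omega$, compatibly with inertia. Let $\cL'$ be the lattice of invariant vectors of $\kt'\otimes F_x^{sep}$ with $v>-1$. Its rank is that of $\Xi$. It is the image of $\cL_x$ by tameness, and $t_x\cL'$ consists of the invariant vectors with $v>0$.

Let $A$ be the local ring of $X_{k_Z}$ at the closed point under $x$, with uniformizer $\varpi$. This point need not be separable over $k_Z$. The module $\mathcal D=A\otimes_{k_Z}\Der_{\bar k}(k_Z)$ acts by derivations on $A$, trivially on the functions that come from $X_{\bar k}$. It thus acts on the separable closure of $k_Z(X)$, where $\tau$ is defined. For $\partial\in\mathcal D$, let $\psi(\partial)$ be the image in $\kt'\otimes F_x^{sep}$ of $\partial\tau\cdot\tau^{-1}\in\ks$, that is,
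\[\psi(\partial)(\omega)=\partial(\omega(\tau))/\omega(\tau).\]
The map $\psi$ is $A$-linear. The tangent space of $Z$ at $a$ is spanned over $\Omega$ by the vectors $\partial a=\theta(\partial\tau\cdot\tau^{-1})$, for $\partial\in\Der_{\bar k}(k_Z)$. Now $\theta$ is injective and $\cL_a$ is generated by its global sections. So Lemma \ref{tangent} shows that \emph{$\cL'$ is contained in the $\co_x$-module spanned by $\psi(\mathcal D)$}.

Let $\mathcal D'$ be the kernel of the map $\mathcal D\to A/\varpi$, $\partial\mapsto\partial\varpi$. The splitting field of $\tau$ is Galois of degree prime to $p$. So the elements $\omega(\tau)$, for $\omega\in\Xi$, lie in $A^{sh}[\varpi^{1/n}]$ for some $n$ prime to $p$. If $\partial\in\mathcal D'$, then $\partial\varpi^{1/n}=\varpi^{1/n}\,\partial\varpi/(n\varpi)$, so $\partial$ preserves this ring and its maximal ideal. Since $\omega(\tau)-1$ lies in that ideal, $\psi(\mathcal D')\subset t_x\cL'$.

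The module $\mathcal D/\mathcal D'$ is cyclic. Hence $\cL'/t_x\cL'$ is a submodule of a cyclic $\co_x$-module, and has dimension at most one. If $x\in X(\bar k)$, we can take $\varpi\in\bar k(X)$. Then $\mathcal D'=\mathcal D$, so $\cL'\subset t_x\cL'$ and $\cL'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{support}]
By Lemma \ref{derivation}, the generic point satisfies (1). At $0$, either it is unbounded, or the reduction of $\tau$ in $T_{ad}$ is killed by no nonzero character, and so has trivial stabilizer in $W$. Property (1), unboundedness and triviality of the stabilizer are constructible conditions, so they extend to a dense open subset of $Z$. When the stabilizer is trivial, inertia acts trivially on $\tau$, and (2) follows.
\end{proof}

\section{Counting points}\label{count}

\subsection{Counting in an anisotropic fibre}
In this section $F=k(X)$ and $\breve F=\bar k(X)$, with ad\`eles $\ab$ and $\breve\ab$. All statements also apply over finite extensions of $k$.

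\begin{prop}\label{trace}
Let $a\in\cAa(k)$. There is a constant $c(a)\ne0$, depending only on the torus $S$ and the Haar measure on $S(\ab)$, such that
\begin{align*}
\Tr(\sigma,(\cK_{G,\kappa})_a)&=c(a)\prod_x\bo^\kappa_a(f_{V_x})&&\text{if }W_a\subset W_\kappa,\\
\Tr(\sigma,(\cK_{H,1})_a)&=c(a)\prod_x\so_{a_H}(f^H_{V_x})&&\text{if }W_a\subset W_H.
\end{align*}
Each trace is zero when the corresponding condition fails.
\end{prop}

\begin{proof}
Put $C=S(\breve\ab)/S(\breve F)$. The sum of the local Kottwitz maps induces an isomorphism $b\mapsto[b]$ from the coinvariants $C_\sigma$ to $\La_{W_a}$. For an induced torus, this is Lang's theorem for a Jacobian and for the groups of local units. The general case follows from a presentation by induced tori. Indeed, both sides are right exact in $X_*(S)$, since tori have no $H^1$ over $\breve F$ and its completions.

We treat $H$, assuming $W_a\subset W_H$; this includes the case of $G$. Choose $\g\in H(F)$ above $a_H$, with $\g=\epsilon(a)$ in the case of $G$. Apart from the trivialization at $\infty$, the $\bar k$-points of the fibre form the quotient groupoid by $S(\breve F)$ of the set of $g\in H(\breve\ab)/H(\breve\OO)$ of degree zero such that $g^{-1}\g g$ lies above $\prod\Gr_x$.

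Each $\mu\in\La_0$ has finite order on the reduced coarse space of the fibre. To see this, let $S_0\subset S$ be the anisotropic subtorus with cocharacters $\La_0$. The stabilizer in $S_0(\ab)$ of any geometric point contains $S_0(F)$ and an open subgroup, so it has finite index. Apply this to the generic points. Thus $\mu\sigma$ is the Frobenius of a twisted form of the coarse space. By the Grothendieck--Lefschetz formula, its trace on $(\cK_H)_a$ is the mass of its groupoid of fixed points, weighted by $\prod f^H_{V_x}(g_x^{-1}\g g_x)$, up to a factor that comes from $[e](e/2)$. The Satake sheaves contribute no sign, because the relative positions of $\phi$ add up to an element of the coroot lattice of $H$. The trivialization at $\infty$ multiplies the mass by $|G^{ab}(k)|$.

The fixed points are the pairs $(b,g)$ with $b\sigma(g)=g$, $b\in t_\infty^\mu S(\breve F)$ and $\deg g=0$, modulo $S(\breve F)$. Consider instead all adelic pairs with $b\sigma(g)=g$ and nonzero weight, modulo $S(\breve\ab)$. These orbits index the terms of the product of the sums \eqref{orb}. The orbit of $(b,g)$ contains a fixed point exactly when $[b]$ is the class of $\mu$; the degree can be corrected by an element of $t_\infty^\La\subset S(\ab)$. Let $Q\subset S(\ab)$ be the stabilizer of $(b,g)$, and let $C^1$ be the part of degree zero of $C^\sigma$. The fixed points in the orbit then form the groupoid $[C^1/Q]$, of mass $\vol(C^1)/\vol(Q)$. Here $S(\ab)/S(F)$ is regarded as an open subgroup of $C^\sigma$. The volume of $C^1$ is finite as soon as one such orbit exists, by Proposition \ref{proper}, and otherwise there is nothing to prove. So, with a constant $c'$ that depends only on $S$ and the measure,
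\[\Tr(\mu\sigma,(\cK_H)_a)=c'\sum_{[b]=\mu}\frac{\prod_xf^H_{V_x}(g_x^{-1}\g g_x)}{\vol(Q)}.\]

All the classes $[b]$ lie in the image of $\La_0$ in $\La_{W_a}$, which is finite. A character of $\La$, restricted to $\La_0$, factors through this image exactly when it is $W_a$-invariant. The left side equals $\sum_{\kappa'}\kappa'(\mu)^{-1}\Tr(\sigma,(\cK_{H,\kappa'})_a)$, where $\kappa'$ runs over the characters of $\La_0$. Fourier inversion in $\mu$ gives the proposition.
\end{proof}

Let $\Delta_\kappa=[\cK_{G,\kappa}]-[\cK_{H,1}]$ in the Grothendieck group of $\cAa$, tensored with $\CC$. By Chebotarev's theorem, an element of this group is determined by its traces over all finite extensions of $k$ \cite[1.1.2]{La}.

\begin{cor}\label{defect}
Assume that the endoscopy is split. The trace of $\Delta_\kappa$ at $a$ is zero unless $W_a\subset W_H$, in which case it is
\[c(a)\Big(\prod_xJ^G_x-\prod_xJ^H_x\Big).\]
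\end{cor}

\begin{proof}
Suppose that $W_a$ lies in $W_\kappa$ but not in $W_H$. By hypothesis, the homomorphism from the Galois group to $W_\kappa/W_H$ is ramified somewhere, so Lemma \ref{ramified} applies. If $W_a\subset W_H$, use the product formula for the discriminants.
\end{proof}

\subsection{Globalization}
In this subsection and the next, $X=\PP^1$ has coordinate $t$, and $r\ge1$.

\begin{lem}\label{approx}
Let $V_0$ be irreducible of highest weight $\la_0$. Consider an elliptic class of $\kc_H(k((t)))$ at which $J^G$ and $J^H$ are not both zero. There are a divisor $\la$ with coefficient $\la_0$ at $0$, and a point $a\in\cAa_\la(k)$ with $W_a\subset W_H$, such that:
\begin{enumerate}
\item $a_H$ is as close as we wish to the given class at $0$;
\item $a$ is unbounded at each $x\in\supp(\la)-\{0\}$;
\item $a(x)\notin\cB$ for $x\notin\supp(\la)\cup\{0\}$;
\item $J^H_x\ne0$ for all $x\ne0$.
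\end{enumerate}
\end{lem}

\begin{proof}
By ellipticity, $H$ has semisimple rank $r$. We work in $\kc_{H'}=H'^{ab}\times\ab^r$, with coordinates $(z,a_1,\dots,a_r)$. In this proof $T'$ and $\omega_i$ refer to $H'$. Over a complete discretely valued field, Hensel's lemma gives the following.

$(*)$ Let $\mu\in X_*(T')$ be strictly antidominant. If $v(z)$ is the image of $\mu$ and $v(a_i)=\langle\omega_i,\mu\rangle$ for all $i$, then $(z,a_i)$ comes from a point of $T'$ of valuation $\mu$.

Indeed, on such points the term $e^{\omega_i}$ dominates the $i$-th character.

Choose $\xi$ in the coroot lattice of $H$, strictly dominant for $H$ and regular for $G$. Put $m_i=\langle\omega_i,\xi\rangle>0$ and $d=\sum_{\alpha\in R}\max(0,\langle\alpha,\xi\rangle)$. Lift the given class to $\kc_{H'}$, and approximate its first coordinate by $z\in H'^{ab}(F)$. Let $\Sigma$ consist of $0$, of the finite places where $z$ is not integral, and of those whose residue field has at most $d$ elements. Let $A$ be the ring of functions on $\ab^1-\Sigma$. For $b\in A^r$ consider the curve
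\[a_H(u)=(z,\ b_1+u^{m_1},\ \dots,\ b_r+u^{m_r}).\]
Choose $b$ so that $(z,b)$ is close to the given class at $0$, and unbounded at the other places of $\Sigma$. Such $b$ are Zariski dense. The preimage of $\cB$ has codimension at least two in $\{z\}\times\ab^r$, so we can also require that the curve misses it over $\bar F$. Then the curve meets it modulo $x$ for only finitely many $x\in\Spec A$.

For each of these $x$, apply $(*)$ over $k_x((1/u))$ with $\mu=-\xi$. It shows that $\kD_G(a_H(u))$ is a polynomial in $u$ of degree exactly $d<|k_x|$ modulo $x$. So some $u_x\in k_x$ is not a root. By the Chinese remainder theorem, choose $u\in k[t]$ congruent to each $u_x$, highly divisible at $\Sigma$, and of large degree. Let $a_H$ be the image of $a_H(u)$ in $\kc_H(F)$.

By $(*)$, at $\infty$ the class $a_H$ comes from some $\tau\in T(F_\infty)$, whose valuation $\mu_\infty$ is $-\deg(u)\xi$ plus a constant. So $\mu_\infty$ is regular for $G$. For $x\in\Sigma-\{0\}$, choose $\mu_x$ such that $H(\co_x)t_x^{\mu_x}H(\co_x)$ meets the class $a_H$. At these places and at $\infty$, let $\la_x$ be the dominant element of $W\mu_x$. At the other places $x\ne0$ put $\la_x=0$; there $a_H$ comes from $H(\co_x)$, by the Steinberg section of $H'$. Now (4) follows from the positivity in \eqref{kato}, and (1), (2), (3) hold by construction.

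The class $a$ is a section of $\cT/W$, since at each place one of $J^G_x$, $J^H_x$ is nonzero. The generators of $\co_{\cT}$ that do not vanish at the reduction of $\tau$ are indexed by the weights in one closed Weyl chamber. So this reduction lies in $\cT^\circ$, and we take it as $\tilde\infty$. Finally, $W_a$ contains the image of a decomposition group at $0$, so $a$ is anisotropic.
\end{proof}

\subsection{The fundamental lemma}
We prove Theorem \ref{FL} by induction on $r$, for all $\kappa$ and all finite extensions of $k$ at once. The case $r=0$ is trivial. By Lemma \ref{levi}, \eqref{fl} holds for classes that are not elliptic, and in particular for unbounded ones. We may assume that $V$ is irreducible.

On $\PP^1$ the endoscopy is split and $\cA^\natural=\cAa$. Given $\la$, let $\mathcal U\subset\cAa$ be the open set of the $a$ that are unbounded at every geometric point of $\supp(\la)-\{0\}$.

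\begin{lem}\label{reduction}
Identity \eqref{fl} holds for trivial $V$. If it holds for all $V$ at the classes with regular reduction, then it holds in general.
\end{lem}

\begin{proof}
We may assume that the class is elliptic and that the two sides are not both zero. Take $\la$ and $a\in\mathcal U(k)$ as in Lemma \ref{approx}, with $V_0=V$. We claim that $\Delta_\kappa=0$ on $\mathcal U$.

Suppose not. Write $\Delta_\kappa$ in the basis of simple perverse sheaves, and let $Z$ be maximal among the supports that occur. On every small enough dense open subset of $Z$, the class $\Delta_\kappa$ is a nonzero virtual local system, so it has a nonzero trace at some point. Theorem \ref{support}, for $G$ or for $H$, applies to the geometric components of $Z$. So we may choose such a point $a'$ with the two properties of that theorem. By Corollary \ref{defect} we have $W_{a'}\subset W_H$. We check that $J^G_x=J^H_x$ at $a'$ for every $x$.
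\begin{itemize}
\item For $x\notin\supp(\la)$, this is Lemma \ref{rankone}.
\item For $x\in\supp(\la)-\{0\}$, the class is unbounded.
\item If $V$ is not trivial, the place $0$ remains. There the class is unbounded, or it is a central element $t^\mu$ times a class with regular reduction. In the second case the hypothesis applies, after twisting $V$ by the character $-\mu$ of $\hat G$. Lemma \ref{base} shows that the base points agree.
\end{itemize}
So the trace at $a'$ is zero, a contradiction. This proves the claim.

Now evaluate at $a$. For $x\ne0$ we have $J^G_x=J^H_x\ne0$, by Lemmas \ref{approx} and \ref{rankone}. So Corollary \ref{defect} gives $J^G_0=J^H_0$, and we conclude by local constancy.
\end{proof}

\begin{lem}\label{duality}
Identity \eqref{fl} holds at the classes with regular reduction.
\end{lem}

\begin{proof}
We may assume that $0$ is a weight of $V$, since otherwise both sides vanish. Extend the polynomials of Proposition \ref{regular} by putting $P_\kappa(w,z)=0$ when $w$ is not elliptic. Then $J^G-J^H=P_\kappa(w,q^{1/2})$ for every type $w$. Fix an elliptic $w$, and enlarge $k$ so that a class of type $w$ with regular reduction exists. Apply Lemma \ref{approx} to this class and the \emph{trivial} representation. We get a divisor $\la'$ and a point $a\in\cAa_{\la'}(k)$. Let $\la$ be obtained from $\la'$ by placing the highest weight of $V$ at $0$. Then $\cA_{\la'}$ is the closed subscheme of $\cA_\la$ where there is no pole at $0$. Remove from $\mathcal U$ the closed set of points of $\cA_{\la'}$ whose value at $0$ is not regular semisimple. We work above the resulting open set, which contains $a$, and we mark with a prime the objects attached to $\la'$.

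On $\cM'_H$, the value $\chi_H(\phi)(0)\in T^\circ/W_H$ defines a $W_H$-torsor, equivariant under $\La_0$. So a class function $P(w,z)$ on $W_H$ with values in $\CC[z^{\pm1}]$ defines a linear combination $\underline P$ of local systems on $\cM'_H$, where $z$ stands for the Tate twist $(-1/2)$. Put
\[N(P)=\big[\pi'_{H*}(\cS'_H\otimes\underline P)\big]_1.\]
At a point over $\mathbb F_q$ of type $w'$ at $0$, the trace of $N(P)$ is $P(w',q^{1/2})$ times the trace of $\cK'_{H,1}$. We have
\[\Delta_\kappa=N(P_\kappa).\]
Indeed, at every point of our open set that comes from $H$, we have $J^G_x=J^H_x$ for all $x\ne0$, by the first part of Lemma \ref{reduction} and the definition of $\mathcal U$. Outside $\cA_{\la'}$ the class is unbounded at $0$, so both traces vanish. On $\cA_{\la'}$ they agree by Corollary \ref{defect}, because the unit function has $J^H_0=1$ there.

The maps $\pi_G$, $\pi_H$, $\pi'_H$ are proper, and $\cS_G$, $\cS_H$, $\cS'_H$ are self-dual. So Verdier duality, extended linearly, sends $\Delta_\kappa$ to $\Delta_{\kappa^{-1}}$ and $N(P)$ to $N(P^\vee)$, where $P^\vee(w,z)=P(w^{-1},z^{-1})$. Hence $N(P_{\kappa^{-1}})=N(P_\kappa^\vee)$. The trace of $\cK'_{H,1}$ at $a$ is not zero, so
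\[P_{\kappa^{-1}}(w,q^{1/2})=P_\kappa(w^{-1},q^{-1/2}).\]
This holds for all large $q$, hence as an identity of Laurent polynomials. The left side has only negative powers of $q$ and the right side only positive ones. So both are zero.
\end{proof}

Lemmas \ref{reduction} and \ref{duality} prove Theorem \ref{FL}. \qed

\subsection{Geometric stabilization}
We prove Theorem \ref{main}, with $X$ again arbitrary. By Theorem \ref{FL} and Corollary \ref{defect}, all the traces of $\Delta_\kappa$ vanish. This is (1).

Take the open set $\cA^\natural$ of Corollary \ref{transv}. Above it $\cS_G=IC_\la$ and $\cS_H$ are pure of weight zero, and $\pi_G$ and $\pi_H$ are proper. By the decomposition theorem (\cite[5.3.8, 5.4.5]{BBD}, and \cite{Sun} for stacks), the perverse sheaves ${}^pH^i(\cK_G)$ and ${}^pH^i(\cK_H)$ are pure of weight $i$ and geometrically semisimple. Over $\bar k$, each of $\cK_G$ and $\cK_H$ is the sum of its shifted perverse cohomology sheaves. Separating the weights in the equation $\Delta_\kappa=0$, we see that ${}^pH^i(\cK_G)_\kappa$ and ${}^pH^i(\cK_H)_1$ have the same semisimplification over $k$. They are therefore isomorphic over $\bar k$. Summing over $i$ gives (2). \qed

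\subsection{Comparison of conventions}\label{conv}

\subsubsection*{The centre}
If $G$ is semisimple, the trivialization at $\infty$ is no additional datum. In general, \cite{B} omits it and works with the stack $\cM^1_H=[\cM_H/G^{ab}]$. Let $Z^0$ be the connected centre of $G$. Twisting by $Z^0$-torsors gives a map $\cM_H\times BZ^0\to\cM^1_H$, which is a gerbe under the finite kernel of $Z^0\to G^{ab}$. So passing to $\cM^1$ tensors both sides of Theorem \ref{main} by $H^*(BZ^0)$, with the same shift and twist.

\subsubsection*{The base field}
Sections \ref{global} and \ref{ic} do not use the finiteness of $k$, except to speak of weights. Over any algebraically closed field of characteristic prime to $|W|$, the proper maps $\pi_G$, $\pi_H$, the smooth maps $\ev$ above $\cA^\natural$, and the action of $\La_0$ spread out over a finitely generated ring. So the isomorphism in Theorem \ref{main}(2) holds over such a field too, by the specialization principle of \cite[\S6]{BBD}.

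\subsubsection*{The signs}
Bouthier uses the functions $\phi_\la=(-1)^{\langle2\rho,\la\rangle}f_V$, with $V$ of highest weight $\la$, and their analogues $\phi^H_\mu$. He puts $b(\phi_\la)=\sum m_\mu\phi^H_\mu$, where the $m_\mu$ are the multiplicities in $V|_{\hat H}$. Let $w$ generate the image of inertia in $W$. The Weyl denominator is anti-invariant, so $v(\delta(\tau)^2)$ is even exactly when $\det w=1$. If the class $a$ meets the support of $f_V$, then \eqref{weyl} gives
\[(-1)^{v(\kD_G(a))+\langle2\rho,\la\rangle}=\det w.\]
The same argument in $H'$ gives the same formula for $H$ and each $\mu$. Multiplying \eqref{fl} by $\det w$, we get
\[(-1)^{v(\kD_G(a))}|\kD_G(a)|^{1/2}\,\bo^\kappa_a(\phi_\la)=(-1)^{v(\kD_H(a_H))}|\kD_H(a_H)|^{1/2}\,\so_{a_H}(b(\phi_\la)),\]
which is \cite[Thm.~0.2]{B}.

\end{document}
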